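\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\rmq}{\noindent\textbf{Remark: }}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\newcommand{\ql}{\overline{\mathbb Q}_\ell}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ab}{\mathbb A}
\newcommand{\tA}{\widetilde{\mathcal A}}
\newcommand{\tW}{\widetilde W}
\newcommand{\tU}{\widetilde U}
\newcommand{\cB}{\mathcal B}
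\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\co}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\kc}{\mathfrak c}
\newcommand{\kg}{\mathfrak g}
\newcommand{\kt}{\mathfrak t}
\newcommand{\kl}{\mathfrak l}
\newcommand{\bff}{\mathbf f}
\newcommand{\bG}{\mathbf G}
\newcommand{\bO}{\mathbf O}

\title[Geometric stabilization for all coweights]{Geometric stabilization of the Hitchin--Frenkel--Ng\^o fibration for all coweights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\noindent\textbf{Abstract:}
We prove geometric stabilization for the Hitchin--Frenkel--Ng\^o fibration as an isomorphism of complexes over the whole anisotropic locus. It holds for every quasi-split group, every endoscopic datum and every Satake sheaf, in every characteristic, with no ampleness hypothesis. After truncation, we extend it to the whole generically strongly regular locus. The proof embeds the fibration in a larger one whose cohomology is pure.
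\medskip

\noindent\textbf{R\'esum\'e:}
Nous \'etablissons la stabilisation g\'eom\'etrique de la fibration de Hitchin--Frenkel--Ng\^o sur tout le lieu anisotrope, pour tout groupe quasi-d\'eploy\'e, tout copoids et toute caract\'eristique. Apr\`es troncature, nous l'\'etendons au lieu g\'en\'eriquement fortement r\'egulier.

\section*{Introduction}

\subsection{The fibration}
Let $X$ be a smooth projective connected curve over an algebraically closed field $k$, and let $G$ be a quasi-split reductive group over $X$. Frenkel and Ng\^o \cite{FN} introduced the stack of pairs $(E,\phi)$, where $E$ is a $G$-torsor and $\phi$ is an automorphism of $E$ away from a moving divisor. A tuple $V$ of representations of ${}^LG$ defines a Satake sheaf $\cS_V$ on this stack. The characteristic polynomial of $\phi$ gives a morphism
\[
f:\cM_G\rightarrow\tA_G .
\]
As in \cite{N} and \cite{Bt}, the tilde indicates that we fix a point $\infty\in X$ and mark a strongly regular element of the maximal torus $T$ above the value of the polynomial at $\infty$. Every generically strongly regular polynomial occurs for a suitable choice of $\infty$.

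Over the anisotropic locus $\tA_G^{ani}$, the complex $f_*\cS_V$ is the geometric form of the global orbital integrals of spherical functions. It splits into summands $(f_*\cS_V)_\kappa$ indexed by elements $\kappa\in\hat T$. The summand for $\kappa=1$ is called stable. Geometric stabilization asks for a description of each summand in terms of the stable summands of endoscopic groups.

\subsection{Earlier results}
For Lie algebras this is Ng\^o's theorem \cite{N}. Chaudouard and Laumon \cite{CL1,CL2} went beyond the anisotropic locus by truncating the Hitchin fibration; see \cite{HD} for non-split groups.

For groups, the main theorem of Bouthier \cite[Thm. 0.1]{Bt} assumes that $G$ and its endoscopy are split, that $G_{der}$ is simply connected, and that the characteristic is prime to the order of the Weyl group. It is stated over an open subset $\mathcal A^{ani,\flat}$, where the coweights are large compared with the singularities of the discriminant. On that subset, \cite{Bt2} identifies $\cS_V$ with a shifted intersection complex. Wang \cite{W} treats quasi-split groups and general endoscopy in characteristic greater than twice the Coxeter number. He proves the same identification on a much larger open subset, still defined by an ampleness condition, and uses it to prove the fundamental lemma for the spherical Hecke algebra. In both works the comparison of sheaves rests on the purity that this identification provides.

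The fundamental lemma itself was proved in large characteristic by Casselman, Cely and Hales \cite{CCH}, and in every positive characteristic by Bartling and Ito \cite{BI}. It gives an equality of Frobenius traces at all anisotropic points. Without purity, this is only an identity in a Grothendieck group, which determines neither the individual cohomology sheaves nor the extensions between them.

\subsection{The main theorem}
Let $S_\kappa(G)$ be the finite set of elliptic endoscopic groups over $X$ attached to $\kappa$. For each $H\in S_\kappa(G)$, choose an embedding $\eta:{}^LH\to{}^LG$. It can always be taken unramified outside $\infty$ and tame at $\infty$. Its ramification defines a Kummer sheaf $\cL_\eta$, which is trivial when $\eta$ is unramified. Write $\nu$ for the transfer of characteristic polynomials. Section \ref{s1} gives the precise definitions.

\begin{thm}\label{main1}
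Let $k$ be any algebraically closed field. For every $G$, $V$ and $\kappa$, there is an isomorphism in $D^b_c(\tA_G^{ani},\ql)$
\[
(f_*\cS_V)_\kappa\simeq\bigoplus_{H\in S_\kappa(G)}\cL_\eta\otimes\nu_*(f^H_*\cS_{\eta^*V})_{st}.
\]
\end{thm}

For split $G$ and split endoscopy, fixing the divisor and restricting to $\mathcal A^{ani,\flat}$ gives the isomorphism of \cite[Thm. 0.1]{Bt}.

\subsection{Outside the anisotropic locus}
Over all of $\tA_G$ the morphism $f$ is in general not of finite type. A generic parameter $\xi$ defines an open substack of $\xi$-stable pairs, which contains all the anisotropic ones. We show that the restriction $f^\xi$ of $f$ to this substack is proper. Let $C$ be the maximal split quotient torus of $G$.

\begin{thm}\label{main2}
Let $k$ be any algebraically closed field. One can attach to every pair $(G,V)$ a complex $K^{st}_{G,V}$ on $\tA_G$ so that, for every generic $\xi$ and every choice of the embeddings $\eta$,
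\[
f^\xi_*\cS_V\simeq\bigoplus_{\kappa\in\hat T/\hat C}\ \bigoplus_{H\in S_\kappa(G)}\cL_\eta\otimes\nu_*K^{st}_{H,\eta^*V}
\]
in $D^b_c(\tA_G,\ql)$. These identities determine the complexes $K^{st}_{G,V}$ up to isomorphism. The restriction of $K^{st}_{G,V}$ to $\tA_G^{ani}$ is $(f_*\cS_V)_{st}$.
\end{thm}

In particular, the isomorphism class of $f^\xi_*\cS_V$ does not depend on $\xi$. The isomorphisms in the two theorems are not canonical. We do not claim that they commute with Frobenius, or that they descend when the marking at $\infty$ is forgotten.

\subsection{What differs from earlier proofs}
We use no purity on $\tA_G$. Near $\infty$, a pair $(E,\phi)$ reduces to the torus, and $\phi$ becomes a $T$-valued function $\gamma$. We allow $\gamma$ to acquire zeros and poles near $\infty$, while requiring that the reduction to $T$ persist. This gives a larger fibration $\cN_G\to\cB$. Up to an affine space bundle, $f$ is obtained from it by base change.

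The new poles kill all obstructions to deformation, so $\cN_G$ is smooth over the local Hecke stack and its cohomology is pure. Since $\phi$ is still a global object, the product formula for transfer factors applies. Since the torus is split at the new singular points, the transfer factors there are elementary. The fundamental lemma then gives an isomorphism of pure complexes on the anisotropic part of $\cB$, which we pull back.

The fundamental lemma is thus an input, needed only in large characteristic. The passage from traces to pure complexes is that of \cite[sect. 8.7]{N}. The idea of restoring purity by enlarging the base is modelled on Laumon's use of versal deformations of plane curves \cite{La2}.
\medskip

Section \ref{s1} contains the definitions, and Section \ref{s2} constructs $\cN_G\to\cB$. Section \ref{s3} proves properness after truncation, and Section \ref{s4} proves smoothness over the Hecke stack. Section \ref{s5} shows that in characteristic zero every support meets the anisotropic locus. Section \ref{s6} counts points. Section \ref{s7} proves the two theorems, passing from finite fields to characteristic zero and then to an arbitrary field.

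\section{The fibration and its endoscopic groups}\label{s1}

Put $X^\circ=X-\{\infty\}$. The prime $\ell$ is invertible in $k$, and all functors are derived.

\subsection{The adjoint quotient}
The group $G$ is the twist of a pinned split group $\bG$ by a connected \'etale Galois cover $X'\to X$ with group $\Theta$. We fix a point of $X'$ above $\infty$. Let $T\subset\bG$ be the maximal torus, $X_*$ its cocharacter lattice and $W_G$ the Weyl group, and put $\tW_G=W_G\rtimes\Theta$. As $\pi_1(X,\infty)$ is topologically finitely generated, we may enlarge $X'$ so that
\begin{equation}\label{large}
\text{every open subgroup of index $\le|W_G|$ in $W_G\rtimes\pi_1(X,\infty)$ comes from $\tW_G$.}
\end{equation}

Put $\kc_G=(X'\times T)/\tW_G$. Let $\theta_G:X'\times T\to\kc_G$ be the quotient map and $\chi_G:G\to\kc_G$ the characteristic polynomial. Let $T^{sr}\subset T$ be the strongly regular locus, where $W_G$ acts freely. Then $X'\times T^{sr}$ is a $\tW_G$-torsor over an open subset $\kc_G^{sr}$. The standard isomorphism $\bG/T\times T^{sr}\simeq\bG\times_{T/W_G}T^{sr}$ has the following meaning.

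\begin{lem}\label{red}
Let $\phi$ be an automorphism of a $\bG$-torsor $E$ over an $X'$-scheme $S$, and let $\gamma\in T^{sr}(S)$ satisfy $\chi_G(\phi)=\theta_G(\gamma)$. Then $E$ has a unique $T$-reduction on which $\phi$ acts by $\gamma$.
\end{lem}

The torus $C$ has character group $X^*(T)^{\tW_G}$. Put $\Lambda=\ker(X_*\to X_*(C))$. The group of characters of $\Lambda$ is $\hat T/\hat C$.

\subsection{Satake sheaves}\label{satake}
Put ${}^LG=\hat G\rtimes\pi_1^{tame}(X^\circ)$. Its representations are taken to be algebraic, with the fundamental group acting through a finite quotient. Fix integers $d_1,\dots,d_m$ and let $X_d=\prod_j(X^\circ)^{(d_j)}$. For $b=(b_j)\in X_d$, we also write $b$ for the divisor $\sum b_j$.

Let $V=(V_1,\dots,V_m)$ be a tuple of representations. Form the fusion product of $d_j$ copies of each $V_j$, push it forward to the Beilinson--Drinfeld Grassmannian over $X_d$, and take invariants under the symmetric groups, which act through the commutativity constraint of \cite{MV}. The result is the Satake sheaf $\cS_V$; compare \cite[sect. 2]{FN}. We normalize it to be perverse on the fibres over $X_d$. Choose a closed subscheme $\Gr_V$, projective over $X_d$ and stable under the arc group, that contains its support. Then $\cS_V$ descends to the quotient $\Hk_V$ of $\Gr_V$ by a sufficiently deep jet group.

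We use two standard properties.
\begin{enumerate}
\item[(S1)] The construction makes sense over a base scheme on which $\ell$ is invertible. It commutes with base change, and $\cS_V$ is universally locally acyclic over the base. See \cite{CHS} for the Satake equivalence over a general base.
\item[(S2)] Over a finite field, after the usual half Tate twist, $\cS_V$ is pure of weight zero. Its trace function is $(-1)^{\sum_x\langle2\rho,\lambda_x\rangle}\prod_vf_{V,v}$. Here $\lambda_x$ is the relative position at the geometric point $x$. The spherical function $f_{V,v}$ has as Satake transform the character of $\bigotimes_j\mathrm{Sym}^{n_{j,v}}V_j$, where $n_{j,v}$ is the multiplicity of $v$ in $b_j$.
\end{enumerate}

\subsection{The fibration}
The base $\tA_G$ classifies triples $(b,a,\tau)$. Here $b\in X_d$, $a$ is a section of $\kc_G$ over $X-b$, and $\tau\in T^{sr}$ lies above $a(\infty)$. Embed $\kc_G$ in a vector bundle. Bounding the poles of $a$ by $n_0b$ defines a closed subscheme of finite type. We take $n_0$ so large that this subscheme contains the images of all the stacks considered, and we work on it.

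The stack $\cM_G$ classifies the following data:
\begin{itemize}
\item a point $(b,a,\tau)$ of $\tA_G$;
\item a $G$-torsor $E$ whose induced $C$-torsor $E_C$ has degree zero, with a trivialization of $E_C$ at $\infty$;
\item an automorphism $\phi$ of $E$ over $X-b$, with relative position in $\Gr_V$, such that $\chi_G(\phi)=a$.
\end{itemize}
We write $\cS_V$ also for its pull-back along $\cM_G\to\Hk_V$.
\medskip

\rmq The trivialization of $E_C$ only serves to remove central automorphisms. The maximal split central torus is isogenous to $C$, so omitting the trivialization tensors the direct image with $H^*(BC)$.
\medskip

Where $a$ is strongly regular, it defines a $\tW_G$-torsor pointed by $\tau$. Let $W_a\subset\tW_G$ be its monodromy group, which surjects onto $\Theta$. The point $(b,a,\tau)$ is \emph{anisotropic} if $\Lambda^{W_a}=0$.

By Lemma \ref{red}, $E$ has a canonical $T$-reduction on the formal disc at $\infty$. An element $\lambda\in\Lambda$ acts on $\cM_G$ by modifying this $T$-torsor by $\lambda$. The action commutes with the maps to $\tA_G$ and $\Hk_V$. Over $\tA_G^{ani}$, we define $(f_*\cS_V)_\kappa$ as the generalized eigenspace of $\Lambda$ for the character $\kappa$. In the setting of \cite{Bt}, this is the action that comes from the surjection of $\Lambda$ onto the component group of the Picard stack.

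\subsection{Stability}\label{stability}
We adapt the notion of \cite{CL1}. Fix a self-dual representation of $\bG\rtimes\Theta$ over $\ZZ$ that is a closed immersion on $\bG$. Its weights $\psi$, counted with multiplicity, define an invariant inner product $(\mu,\mu')=\sum\psi(\mu)\psi(\mu')$ on $X_*$. The representation attaches to $E$ a vector bundle $\cF$ of degree zero.

Let $m=(E,\phi)$ be a geometric point. An element $\mu\in\Lambda^{W_a}$ is a rational cocharacter of the generic centralizer of $\phi$, so it grades the generic fibre of $\cF$. Let $\cF_{\ge j}$ be the subbundle generically spanned by the weights $\ge j$, and put
\[
\deg_m(\mu)=\sum_{j\in\ZZ}\deg\cF_{\ge j}=\sum_{j\in\ZZ}j\deg(\cF_{\ge j}/\cF_{\ge j+1}).
\]
This is the degree of the character $(\mu,\cdot)$ on the parabolic reduction of $E$ defined by $\mu$. So $\deg_m$ extends to $\Lambda_\QQ^{W_a}$ and is linear on each closed cone cut out by the root hyperplanes. The injections $\cF_{\ge j}\oplus\cF_{<j}\to\cF$ give
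\begin{equation}\label{opp}
\deg_m(\mu)+\deg_m(-\mu)\le0 .
\end{equation}

\begin{defi}
Let $\xi:\Lambda\to\QQ$ be linear. The point $m$ is $\xi$-stable if $\deg_m(\mu)<\xi(\mu)$ for all nonzero $\mu\in\Lambda^{W_a}$. The parameter $\xi$ is generic if $\xi(\Lambda^\Gamma)\not\subset\ZZ$ for each subgroup $\Gamma\subset\tW_G$ such that $\Lambda^\Gamma$ has rank one.
\end{defi}

The cones above contain no line, because $\Lambda^{\tW_G}=0$. Each of their extremal rays spans some $\Lambda^\Gamma_\QQ$. Stability can be tested on these rays. Since $\deg_m$ takes integer values, the non-strict inequalities imply the strict ones when $\xi$ is generic.

\subsection{Endoscopic data}
For $\kappa\in\hat T$, let $\hat H$ be its connected centralizer in $\hat G$, and let $W_H$ be the Weyl group of $\hat H$. Define $S_\kappa(G)$ as the set of subgroups $\tW_H\subset\tW_G$ such that:
\begin{itemize}
\item $\tW_H$ fixes $\kappa$;
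\item $\tW_H\to\Theta$ is surjective with kernel $W_H$;
\item $\Lambda^{\tW_H}=0$.
\end{itemize}
By \eqref{large}, these are all the pointed elliptic endoscopic data over $X$ attached to $\kappa$. The set depends only on $\kappa$ modulo $\hat C$, and it is empty for all but finitely many classes.

The stabilizer in $\tW_H$ of the positive roots of $\hat H$ is isomorphic to $\Theta$. Its action defines a quasi-split group $H$ over $X$ with the same $T$, $C$ and $\Lambda$. There is a finite morphism $\nu:\kc_H\to\kc_G$. It induces a map to $\tA_G$ from the open subset of $\tA_H$ where $\tau$ is strongly regular for $G$. The symbol $\nu_*$ denotes restriction to this open subset followed by direct image.

\begin{lem}
The inclusion $\hat H\subset\hat G$ extends to an $L$-embedding $\eta:{}^LH\to{}^LG$ that centralizes $\kappa$.
\end{lem}
\begin{proof}
Consider the subgroup of $\hat G\rtimes\Theta$ generated by $\hat H$ and representatives of $\tW_H$. It centralizes $\kappa$. The stabilizer in it of a pinning of $\hat H$ is an extension of $\Theta$ by $Z(\hat H)$. This extension contains a finite subgroup $\Theta_1$ that surjects onto $\Theta$. We must lift $\pi_1^{tame}(X^\circ)\to\Theta$ to $\Theta_1$.

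Write the kernel of $\Theta_1\to\Theta$ as $Z_p\times Z'$, where $Z_p$ is the primary part for the characteristic. A lifting to $\Theta_1/Z'$ exists over $X$, because $H^2(X,Z_p)=0$. A lifting to $\Theta_1/Z_p$ exists over $X^\circ$, because $H^2(X^\circ,Z')=0$, and it is tame. Together they give the lifting to $\Theta_1$.
\end{proof}

On the preimage of $X^\circ$ in $X'$, such an embedding is a local system with finite monodromy in $Z(\hat H)\subset\hat T$. Let $\eta_\infty$ be the Kummer $\hat T$-local system on $\mathbb G_m$ whose monodromy at $0$ is that of $\eta$ at the marked point. Let $\cL_\eta$ be the Kummer sheaf on $T$ such that $\lambda^*\cL_\eta=\lambda(\eta_\infty)^{-1}$ for all $\lambda\in X_*=X^*(\hat T)$. We use the same symbol for its pull-back by $\tau$.

\section{The enlarged fibration}\label{s2}

\subsection{Conventions}
Fix a group $G_0$, and drop the index from $W_{G_0}$, $\tW_{G_0}$, $\kc_{G_0}$ and $\theta_{G_0}$. From now on, strong regularity refers to $G_0$. The letter $G$ denotes $G_0$ or any of the finitely many groups obtained from it by iterated elliptic endoscopy. Thus $\tW_G\subset\tW$ and $\tW_G\cap W=W_G$. There is a finite map $\nu:\kc_G\to\kc$, \'etale over $\kc^{sr}$. We fix finitely many tuples $V$ and embeddings $\eta$ for these groups.

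Choose an affine \'etale neighbourhood $Y\to X'$ of the marked point, containing a single point above $\infty$, again denoted $\infty$. Choose an \'etale map $t:Y\to\ab^1$ with $t^{-1}(0)=\infty$. By Abhyankar's lemma we may assume that each $\eta$ restricts to $t^*\eta_\infty$ on $Y-\infty$.

In Sections \ref{s2} to \ref{s4}, we allow $X$, its covers, $Y$ and $t$ to be defined over a connected excellent affine scheme $S_0$ on which $\ell$ is invertible. The fibres of $X'$ are assumed geometrically connected. Condition \eqref{large} is not required in Sections \ref{s2} to \ref{s6}, except in \S\ref{return}.

\subsection{The base}
Choose coordinates $z_1,\dots,z_r$ on $T$ and an integer $N\ge1$ with
\begin{equation}\label{N}
N>|\tW|(2g_X-2).
\end{equation}
Choose finitely many elements of $\ZZ[T]^W$ whose common zero locus is $T-T^{sr}$, and let $\Sigma$ be the affine space of their linear combinations. Choose $e$ and $n$ so that, for all $h\in\Sigma$, the function $P_h=(z_1\cdots z_r)^eh$ is a polynomial of degree $<n$ divisible by $z_1\cdots z_r$. Then
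\[
Q_h(t,y)=t^{nN}P_h(t^{-N}y_1,\dots,t^{-N}y_r)
\]
is a polynomial divisible by $ty_1\cdots y_r$.

For a relative effective divisor $D$ finite over a ring $R$, let $\hO_D$ be the completion along $D$. Let $F_D$ be the ring of the punctured formal neighbourhood.

\begin{defi}
An $R$-point of $\cB^\natural$ is a tuple $(b,h,D,y,a)$ as follows.
\begin{itemize}
\item $b\in X_d(R)$ and $h\in\Sigma(R)$.
\item $D\subset Y_R$ is finite locally free of degree $nN$ over $R$ and contains $\infty$. It maps to $X_R$ and to $\ab^1_R$ by closed immersions, and its image in $X_R$ is disjoint from $b$.
\item $y\in\hO_D^{\,r}$, and $Q_h(t,y)$ generates the ideal of $D$. Hence $\gamma:=t^{-N}y$ lies in $T^{sr}(F_D)$.
\item $a$ is a section of $\kc$ over $X_R-(b\cup D)$, with poles along $b$ bounded by $n_0b$, whose restriction to $F_D$ is $\theta(\gamma)$.
\end{itemize}
\end{defi}

The completions of $Y_R$, $X_R$ and $\ab^1_R$ along $D$ coincide. In particular, every $G$ is identified with its split form over $\hO_D$. To show that $\cB^\natural$ is of finite type we use a form of Newton's method, as in \cite{El}.

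\begin{lem}\label{newton}
Let $A$ be a noetherian ring, $\delta\in A$, and $P$ an $A$-algebra of finite type such that $P[1/\delta]$ is \'etale over $A[1/\delta]$. There are integers $m>2c\geq 0$ with the following property. If $A'$ is a $\delta$-adically complete $A$-algebra without $\delta$-torsion, then each $A$-homomorphism $P\to A'/\delta^m$ is congruent modulo $\delta^{m-c}$ to a unique $A$-homomorphism $P\to A'$.
\end{lem}
\begin{proof}
Write $P=A[x_1,\dots,x_l]/I$. The map $I/I^2\to\bigoplus P\,dx_i$ is an isomorphism after inverting $\delta$. So there are $g_i\in I$ and integers $c,c'$ such that $dg_i\equiv\delta^cdx_i$ modulo $I$ and $\delta^{c'}I\subset(g_1,\dots,g_l)+I^2$. Take $m>2c+c'$.

Suppose that $I(x)\subset\delta^mA'$, and put $x'=x-\delta^{-c}g(x)$. Taylor's formula gives $g(x')\equiv0$ modulo $\delta^{2m-2c}$ and $I(x')\subset\delta^{m-c}A'$. Hence $I(x')\subset\delta^{2m-2c-c'}A'\subset\delta^{m+1}A'$. Iterating gives a solution. If two solutions are congruent modulo $\delta^j$ with $j>c$, Taylor's formula for $g$ shows that they are congruent modulo $\delta^{2j-c}$. So they are equal.
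\end{proof}

\begin{prop}
The functor $\cB^\natural$ is a separated $S_0$-scheme of finite type.
\end{prop}
\begin{proof}
The elements $t$ and $y_i$ divide an equation of $D$, so the poles of $a$ along $D$ are bounded by a fixed multiple of $D$. The tuples $(b,h,D,a)$ with these bounds form a separated scheme of finite type. We work over an affine open subset on which the ideal of $D$ in $A=\hO_D$ has a generator $\delta$.

Let $P$ be the $A$-algebra with generators $y_i$ and $u^{\pm1}$, subject to $Q_h(t,y)=u\delta$ and to the equations $\theta(t^{-N}y)=a$ with denominators cleared. Then $P[1/\delta]$ is \'etale over $A[1/\delta]$, since $\theta$ is \'etale where $h\ne0$. The functor $\cB^\natural$ classifies homomorphisms from $P$ to the completion along $D$. It is the limit of the affine schemes of finite type $\cB_m$ that classify homomorphisms modulo $\delta^m$. By Lemma \ref{newton}, the projection $\cB^\natural\to\cB_m$ has a left inverse for some $m$. It is therefore a closed immersion.
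\end{proof}

\subsection{Monodromy}
Let $U\subset X\times\cB^\natural$ be the union of $D$ and the locus where $a$ is defined and strongly regular. It is open, because $a$ is strongly regular over $F_D$. The $\tW$-torsor defined by $a$ on $U-D$ is trivialized over $F_D$ by $\gamma$. By formal gluing, it extends to a $\tW$-torsor $\tU\to U$ with a section over $D$.

For a geometric point $s$, let $\tU_s^0$ be the connected component of $\tU_s$ containing the value of this section at $\infty$. Let $W_s\subset\tW$ be its stabilizer. The union of the $\tU_s^0$ is open in $\tU$ \cite[15.6.5]{EGA}. Thus the condition $w\in W_s$ is open for each $w$, and so is the anisotropy condition $\Lambda^{W_s}=0$.

\begin{lem}\label{open}
The following conditions define an open subscheme $\cB\subset\cB^\natural$.
\begin{enumerate}
\item[(B1)] The sum of the valuations at the points of $D_s$ is zero for each $z_i(\gamma)$, and for $1-\alpha(\gamma)$ for each root $\alpha$ of $G_0$.
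\item[(B2)] The section over $D_s$ lies in $\tU_s^0$.
\item[(B3)] The group $W_s\cap W$ is generated by the inertia groups of $\tU_s^0$ over $X_s$.
\end{enumerate}
\end{lem}
\begin{proof}
The total valuation of a unit of $F_D$ is the degree of the line bundle that it defines by gluing. It is locally constant, which settles (B1). Condition (B2) is open because $D$ is finite over the base and the union of the $\tU_s^0$ is open.

Condition (B3) is constructible, since the smooth compactification of $\tU_s^0$ spreads out from a geometric generic point. We check that it is stable under generization. Take a complete discrete valuation ring $R$ with algebraically closed residue field, and an $R$-point with generic point $s_1$ and special point $s_0$. The marked component of $\tU_R$ is a $W_{s_1}$-torsor. Let $I\subset W_{s_1}\cap W$ be generated by the inertia groups at $s_1$. The quotient of the torsor by $I$ is unramified in codimension one on $X_R$. By purity of the branch locus it extends to a connected finite \'etale cover of $X_R$, whose special fibre is then connected. So $W_{s_0}\to W_{s_1}/I$ is surjective and kills inertia. If $s_0$ satisfies (B3), then $W_{s_1}/I$ is a quotient of $\Theta$, and $s_1$ satisfies (B3).
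\end{proof}

On $\cB$, the zero scheme of $y_i$ is a relative divisor of degree $N$ in $\ab^1$. Thus $y_i=u_ip_i(t)$ for a unique unit $u_i\in\hO_D^\times$ and a unique monic polynomial $p_i$ of degree $N$ with zeros in $D$. We define
\[
\tau=(u_i(\infty))_i:\cB\rightarrow T,
\]
and we use it to pull the sheaves $\cL_\eta$ back to $\cB$.

\subsection{The total space}
\begin{defi}
The stack $\bff_G:\cN_G\to\cB$ classifies, over a point $(b,h,D,y,a)$:
\begin{itemize}
\item a $G$-torsor $E$ on $X$, with $E_C$ of degree zero and trivialized at $\infty$;
\item an automorphism $\phi$ of $E$ over $X-(b\cup D)$, with relative position in $\Gr_V$ along $b$, such that $\nu\chi_G(\phi)=a$;
\item a $T$-reduction of $E$ over $\hO_D$ on which $\phi$ acts by $\gamma$.
\end{itemize}
\end{defi}

By Lemma \ref{red}, the last datum is unique if it exists. It exists exactly when $\chi_G(\phi)=\theta_G(\gamma)$ over $F_D$ and the resulting section of the affine scheme $E/T$ has no pole along $D$. These are closed conditions, and the poles of $\phi^{\pm1}$ are uniformly bounded. Hence $\cN_G$ is affine of finite type over $\Bun_G\times\cB$.

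Restriction to a formal neighbourhood of $b$ gives a map $\cN_G\to\Hk_V$, along which we pull back $\cS_V$. An element $\lambda\in\Lambda$ acts on $\cN_G$ by multiplying the gluing isomorphism over $F_D$ by $t^\lambda$. This action commutes with the maps to $\cB$ and $\Hk_V$.

Suppose that the fibre of $\cN_G$ at a geometric point $s$ is nonempty. On $\tU_s^0$, away from $D$, the section $\chi_G(\phi)$ and the tautological map to $\kc_G$ are two liftings of $a$ that agree near $\infty$. They are therefore equal. It follows that $W_s\subset\tW_G$, and that $a_G:=\chi_G(\phi)$ depends only on $s$. The generic centralizer of $\phi$ is the twist $J$ of $T$ by $\tU_s^0$. Conversely, if $W_s\subset\tW_G$, the tautological map descends to a section $a_G$. By (B2), it equals $\theta_G(\gamma)$ at every point of $D_s$.

\subsection{Recovering the original fibration}\label{return}
Suppose that $S_0=\Spec k$ and that \eqref{large} holds. Let $\mathcal A^+\to\tA_{G_0}$ be the affine space bundle of those $h\in\Sigma$ with $h(\tau)=1$. At a point of $\mathcal A^+$, the element $\tau$ extends uniquely to a lifting $\gamma\in T(R[[t]])$ of $a$. Put $y=t^N\gamma$ and $D=nN\infty$. This defines a morphism $\iota:\mathcal A^+\to\cB^\natural$.

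Conditions (B1) and (B2) clearly hold on its image. The monodromy group of $a$ in $W\rtimes\pi_1(X,\infty)$ has index at most $|W|$, and its intersection with $W$ is generated by inertia. So \eqref{large} gives (B3). Thus $\iota$ maps to $\cB$, and it commutes with the two maps called $\tau$. Lemma \ref{red} gives
\begin{equation}\label{bc}
\cN_G\times_\cB\mathcal A^+=\cM_G\times_{\tA_{G_0}}\mathcal A^+ ,
\end{equation}
where $\cM_G$ is restricted to the locus on which $\tau$ is strongly regular for $G_0$. This identification respects $\cS_V$ and the action of $\Lambda$.

\section{Properness}\label{s3}

We define stability on $\cN_G$ as in \S\ref{stability}, with $W_s$ in place of $W_a$.

\begin{thm}\label{proper}
For generic $\xi$, the $\xi$-stable points form an open substack $\cN_G^\xi$. The morphism $\bff_G^\xi:\cN_G^\xi\to\cB$ is proper, with finite diagonal.
\end{thm}

\subsection{Openness and boundedness}
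\begin{lem}
The stable locus is open and of finite type.
\end{lem}
\begin{proof}
In an integral family, $W_s$ is generically constant, and the finitely many filtrations that test stability spread out from the geometric generic point. So stability is constructible. Under specialization, $\Lambda^{W_s}$ can only grow. Also, the limit of $\cF_{\ge j}$ is a subsheaf of full rank in the corresponding subbundle of the special fibre, so $\deg_m(\mu)$ can only increase. Hence stability is open.

For boundedness, take a stable point and pull $E$ back to $X'$. Its canonical parabolic reduction \cite{Be} is unique, hence $\Theta$-equivariant. Its slope $\mu_E\in X_*\otimes\QQ$ is dominant and $\Theta$-invariant, and has image zero in $X_*(C)_\QQ$. Torsors of bounded slope form a bounded family, and so do their descent data to $X$. It therefore suffices to bound $\langle\alpha,\mu_E\rangle$ for each simple root $\alpha$.

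By \cite{Ha}, the semistable Levi torsor has a Borel reduction whose degrees on the simple roots of the Levi are uniformly bounded below. Semistability bounds the degrees on its fundamental weights above. So the canonical reduction is refined by a Borel reduction of degree $\mu_E+O(1)$.

Consider a Weyl module whose highest weight is a positive multiple of the fundamental weight attached to $\alpha$. In the associated bundle, let $\mathcal H$ be the highest weight line. The quotient by $\mathcal H$ is filtered by line bundles of degree at most $\deg\mathcal H-\langle\alpha,\mu_E\rangle+O(1)$. The poles of $\phi$ have bounded degree. So $\phi$ preserves $\mathcal H$ once $\langle\alpha,\mu_E\rangle$ exceeds a constant.

In that case the same holds for each root in the orbit $\Theta\alpha$. Thus $\phi$ preserves the reduction to the standard parabolic obtained by removing this orbit, and this reduction descends to $X$. The parabolic then contains $J$. It is defined by some $\mu\in\Lambda^{W_s}$ conjugate under $W_G$ to $\mu_\alpha$, a fixed positive multiple of the sum of the fundamental coweights attached to $\Theta\alpha$. Stability gives
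\[
(\mu_\alpha,\mu_E)/|\Theta|=\deg_m(\mu)<\max_{w\in W_G}\xi(w\mu_\alpha).
\]
Inner products of fundamental coweights are non-negative, so this bounds $\langle\alpha,\mu_E\rangle$.
\end{proof}

\subsection{Extensions over a trait}
We use elementary modifications, as do Langton \cite{Lg} and Chaudouard--Laumon \cite{CL1}. Let $R$ be a complete discrete valuation ring with uniformizer $\varpi$ and algebraically closed residue field. Fix a point of $\cB(R)$ with generic point $s_1$ and special point $s_0$, and a stable point $m=(E,\phi)$ over $s_1$. Let $\mathfrak E$ be the set of extensions of $m$ to a point of $\cN_G(R')$, in the limit over finite extensions $R'$ of $R$. We must show that exactly one element of $\mathfrak E$ has stable special fibre.

\begin{lem}
The set $\mathfrak E$ is an affine space under $\mathfrak a=\Lambda_\QQ^{W_{s_0}}$.
\end{lem}
\begin{proof}
Let $\hO$ be the completed local ring of $X_R$ at the generic point of the special fibre. An extension of $(E,\phi)$ over $\hO$ gives one outside finitely many closed points of $X_R$. The torsor then extends uniquely to $X_R$ \cite[Thm. 6.13]{CTS}, and $\phi$ extends to $X_R-(b\cup D)$ by normality. The conditions along $b$ and $D$ are closed, so they still hold.

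Over the strict henselization of $\hO$, Lemma \ref{red} shows that extending $(E,\phi)$ amounts to extending a $T$-torsor. These extensions form a torsor under $X_*$. The Galois group of the residue field acts on it through a finite quotient, with linear part $W_{s_0}$. Passing to the limit over $R'$ replaces $X_*$ by $X_*\otimes\QQ$. By averaging, the fixed points then form a nonempty affine space under $(X_*\otimes\QQ)^{W_{s_0}}$. The trivialization of $E_C$ extends exactly on one fibre of the projection to the corresponding affine space under $X_*(C)_\QQ$.
\end{proof}

We fix the sign of the action as follows. Let $x$ be defined over $R$, with vector bundle $\cF$, and let $\mu\in\Lambda^{W_{s_0}}$. Then $\mu$ gives a grading $\cF\otimes\hO=\bigoplus\cF_i$. The vector bundle $\cF'$ of $x+\mu$ satisfies $\cF'\otimes\hO=\bigoplus\varpi^{-i}\cF_i$. We write $\deg_x$ for the degree function of the special fibre of $x$.

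\begin{lem}\label{psi}
There is a function $\Psi:\mathfrak E\to\QQ$ such that, for $x\in\mathfrak E$ and $\mu\in\mathfrak a$,
\begin{equation}\label{ineq}
\Psi(x+\mu)-\Psi(x)\ge\xi(\mu)-\deg_x(\mu).
\end{equation}
Equality holds for arbitrarily small positive multiples of $\mu$. If it holds for all positive multiples, then $W_{s_1}$ fixes $\mu$ and $\deg_m(\mu)=\deg_x(\mu)$.
\end{lem}
\begin{proof}
The degree of coherent sheaves on the special fibre extends additively to coherent sheaves killed by a power of $\varpi$. Let $x,x'$ be defined over an extension of ramification index $e$, with bundles $\cF,\cF'$. Put
\[
\Psi(x')-\Psi(x)=\xi(x'-x)-\tfrac1e\deg(\cF'/\varpi^l\cF),\qquad l\gg0.
\]
The special fibre $\bar\cF$ has degree zero. So this expression is independent of $l$ and additive in triples of points. It is also independent of the extension. It thus defines $\Psi$ up to a constant.

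After extending $R$, assume that $x$ is defined over $R$, that $\mu$ is integral, and that $x'=x+\mu$. Let $\cI_j\subset\bar\cF$ be the image of $\cF\cap\varpi^j\cF'$. Its saturation is $\bar\cF_{\ge j}$. The sheaves $\varpi^{-j}\cF\cap\cF'$ induce a filtration of $\cF'/\varpi^l\cF$ with graded pieces $\cI_j$, for $j>-l$. Hence
\[
\deg(\cF'/\varpi^l\cF)=\sum_j\deg\cI_j\le\deg_x(\mu),
\]
with equality exactly when every $\cI_j$ is saturated. This proves \eqref{ineq}.

A local section of $\cF$ that reduces into $\bar\cF_{\ge j}$ has its components in $\cF_i$ divisible by $\varpi$ for $i<j$. Adjoin $\varpi^{1/e}$, where $e$ exceeds all differences of weights. These sections then show that the sheaves $\cI_j$ for $x+\mu/e$ are saturated. So equality holds for $\mu/e$.

Finally, suppose that equality holds for $c\mu$, for every integer $c\ge1$. Let $\cF'$ be the bundle of $x+c\mu$. The local sections of $\cF\cap\varpi^{cj}\cF'$ generate $\bar\cF_{\ge j}$, and modulo $\varpi^c$ they lie in $\bigoplus_{i\ge j}\cF_i$. So $\bigoplus_{i\ge j}\cF_i/\varpi^c$ extends to a subbundle of $\cF/\varpi^c$, necessarily unique. By Grothendieck's existence theorem, these subbundles come from a subbundle of $\cF$ over $X_R$. Over $\hO$ it is the sum of the weight spaces of $J$ with $\psi(\mu)\ge j$. Since it is defined over the function field of $X_R$, this set of weights is stable under $W_{s_1}$. This holds for all $j$, and the weights span $X^*(T)$, so $W_{s_1}$ fixes $\mu$. The degree of a subbundle is constant in the family, so $\deg_m(\mu)=\deg_x(\mu)$.
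\end{proof}

\subsection{Proof of Theorem \ref{proper}}
If the special fibre of $x$ is stable, then \eqref{ineq} shows that $x$ is a strict global minimum of $\Psi$. This proves uniqueness. The diagonal of $\bff_G^\xi$ is therefore proper, and it is finite because it is affine.

By \eqref{opp} and \eqref{ineq}, the restriction of $\Psi$ to any line has a supporting line at each point. So $\Psi$ is convex, and it extends continuously to the associated real affine space. By Lemma \ref{psi}, its derivative at $x\in\mathfrak E$ in the direction $\mu$ is $\xi(\mu)-\deg_x(\mu)$. Its subdifferential is therefore
\[
\partial\Psi(x)=\{p\in\mathfrak a_{\mathbb R}^*:\ p(\mu)\le\xi(\mu)-\deg_x(\mu)\ \text{for all }\mu\}.
\]
It suffices to take for $\mu$ the primitive generators of the finitely many extremal rays, and for these $\deg_x(\mu)\in\ZZ$. So all these polytopes are cut out by rational hyperplanes from one locally finite arrangement. Let $p_x$ be the point of least norm in $\partial\Psi(x)$. It is rational, and the numbers $|p_x|$ take finitely many values in any bounded interval. Choose $x$ with $|p_x|$ minimal.

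If $p_x=0$, then $\deg_x\le\xi$, and the special fibre is stable because $\xi$ is generic. Suppose that $p_x\ne0$, and define $\mu$ by $(\mu,\cdot)=-p_x$. The initial slope of $\Psi$ on the ray $x+c\mu$ is $-|p_x|^2$. The slopes on this ray lie in a discrete set, so $\Psi$ is piecewise affine on it, with rational breakpoints. Suppose that there is a first breakpoint $x'$. The supporting affine function with slope $p_x$ touches $\Psi$ at $x'$, so $p_x\in\partial\Psi(x')$. Minimality gives $p_{x'}=p_x$. The slope after $x'$ is then still $-|p_x|^2$, a contradiction.

So $\Psi$ is affine on the whole ray. By Lemma \ref{psi}, $W_{s_1}$ fixes $\mu$ and $\deg_m(\mu)=\xi(\mu)+|p_x|^2$. This contradicts the stability of $m$. \qed

\section{The transversality theorem}\label{s4}

The following statement replaces the local models of \cite{Bt2} and \cite{W}. It needs no condition on $V$.

\begin{thm}\label{smooth}
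The morphism $\cN_G\to\Hk_V$ is smooth.
\end{thm}

\subsection{A vanishing lemma}
Fix a geometric point $(E,\phi)$ of $\cN_G$ above $s$, with adjoint bundle $\kg_E$. The $T$-reduction gives a projection $\pr:\kg_E\otimes F_D\to\kt\otimes F_D=F_D^r$ that kills the root spaces. Put
\[
\kl=\bigoplus_iy_i^{-1}\hO_D\subset\kt\otimes F_D .
\]
Let $\Res_D$ be the sum of the residues at the points of $D$. It identifies the linear dual of $(\kt\otimes F_D)/\kl$ with $\kl^\perp=\bigoplus_iy_i\hO_D\otimes\Omega_X$.

A character $\psi\in X^*(T)^{W_s}$ is a character of $J$. Its differential, extended by zero on the root spaces, is a section $d\psi$ of $\kg_E^*$ over $U_s$. By (B2), it equals $\psi\circ\pr$ along $D$.

\begin{lem}\label{vanish}
Let $\psi\in X^*(T)^{W_s}$, $\omega_0\in H^0(X^\circ,\Omega_X)$ and $\omega_1\in\kl^\perp$. Suppose that
\[
\Res_D\langle\psi\,\omega_0-\omega_1,\pr\zeta\rangle=0\quad\text{for all }\zeta\in H^0(X-D,\kg_E).
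\]
Then $\omega_1=0$, and $d\psi\cdot\omega_0$ is a regular section of $\kg_E^*\otimes\Omega_X$ over $X-D$. In particular, the map
\begin{equation}\label{surj}
\pr:H^0(X-D,\kg_E)\rightarrow(\kt\otimes F_D)/\kl
\end{equation}
is surjective.
\end{lem}
\begin{proof}
By Serre duality, $(\psi\,\omega_0-\omega_1)\circ\pr$ is the restriction of a section $\omega\in H^0(X-D,\kg_E^*\otimes\Omega_X)$. So $\omega_1\circ\pr$ is the restriction of the rational section $\omega'=d\psi\cdot\omega_0-\omega$, which is thus regular along $D$.

Let $\pi:\widetilde X\to X$ be the smooth compactification of $\tU_s^0$. On $\widetilde X$, the torsor $E$ has a generic $T$-reduction. The sections $\omega$ and $\omega'$ kill its root spaces, since they do so near the marked point. The $T$-reduction defines a Borel reduction, which extends to all of $\widetilde X$. The quotient of the corresponding bundle of Borel subalgebras by its nilradical is $\kt\otimes\co_{\widetilde X}$. So the restrictions of $\omega$ and $\omega'$ to $\kt$ are rational sections of $\kt^*\otimes\pi^*\Omega_X$, each regular wherever the original section is.

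The restriction of $\omega'$ is regular above $D$. It is also regular above $X-D$, because the restriction of $d\psi\cdot\omega_0$ is $\psi\,\pi^*\omega_0$. Its $i$-th component vanishes on the zeros of $y_i$. By (B1) and (B2), these give a divisor of degree $N$ on $\widetilde X$. By \eqref{N}, we have $N>\deg\pi^*\Omega_X$. Hence $\omega'=0$. The last assertion follows by taking $\psi=0$.
\end{proof}

\subsection{Proof of Theorem \ref{smooth}}
Let $R\to R_0$ be a surjection of artinian local rings over $S_0$, with algebraically closed residue field and kernel $I$ of length one. Take a point $(E_0,\phi_0,\dots)$ of $\cN_G(R_0)$ and a lifting to $R$ of its image in $\Hk_V$. The open complement of $D$, and the completion along $D$, depend only on its support. So they are already defined over $R$.

We first lift over the affine curve $X_R-D$. Lift $E_0$ to a torsor $E$. Since the arc group is formally smooth, $\phi_0$ has a lifting near $b$ with the prescribed image in $\Hk_V$. It also has a lifting on the affine scheme $X_R-(b\cup D)$. The obstruction to making the two agree, up to right multiplication by an arc along $b$, lies in $H^1(X-D,\kg_E)\otimes I=0$. We obtain a lifting $\phi$ with the prescribed image. We are still free to replace it by $\phi(1+\zeta)$, with $\zeta\in H^0(X-D,\kg_E)\otimes I$.

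Since $\theta_G$ is \'etale on $T^{sr}$, the element $\gamma_0$ lifts uniquely to $\gamma\in T(F_D)$ above $\chi_G(\phi)$. Lift $y_0$ to some $y'\in\hO_D^{\,r}$, and write $\gamma=t^{-N}y'(1+\epsilon)$ with $\epsilon\in\kt\otimes F_D\otimes I$. Then $y=t^N\gamma$ is integral if and only if $\epsilon\in\kl\otimes I$. Replacing $\phi$ by $\phi(1+\zeta)$ adds $\pr\zeta$ to $\epsilon$. By the surjectivity of \eqref{surj}, we can make $y$ integral.

By Lemma \ref{red}, $E$ has a $T$-reduction over $F_D$ on which $\phi$ acts by $\gamma$. Trivialize the $T$-reduction of $E_0$ on the formal neighbourhood of $D$, and lift this trivialization over $F_D$. Gluing with the trivial $T$-torsor extends $E$ to $X_R$. Lift $h$ and the trivialization of $E_C$ arbitrarily, and put $a=\nu\chi_G(\phi)$. Define $D$ over $R$ by the equation $Q_h(t,y)=0$. It is a flat lifting of the given divisor, and it contains $\infty$ because $t$ divides $Q_h$. The remaining conditions are open. We have lifted the point. \qed

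\section{The support theorem}\label{s5}

For Lie algebras, the next statement is due to Chaudouard and Laumon \cite{CL2}. Our proof excludes supports by local acyclicity, in the manner of Migliorini and Shende \cite{MS}.

\begin{thm}\label{support}
Let $S_0$ be the spectrum of an algebraically closed field of characteristic zero, and let $\xi$ be generic. Then $\bff^\xi_{G,*}\cS_V$ is a direct sum of shifted simple perverse sheaves whose supports all meet $\cB^{ani}$.
\end{thm}
\begin{proof}
By Theorem \ref{smooth}, $\cS_V$ is semisimple of geometric origin on $\cN_G^\xi$. By Theorem \ref{proper}, this is a Deligne--Mumford stack proper over $\cB$. So the decomposition theorem applies \cite[6.2.5]{BBD}, \cite{Sun}.

Suppose that a summand has support $Z$ disjoint from $\cB^{ani}$. There is then a nonzero $\mu\in\Lambda$ fixed by $W_s$ for all $s\in Z$. Put $\psi=(\mu,\cdot)$. Gluing trivial line bundles by $\psi(\gamma)\in F_D^\times$ gives a line bundle on $X$, trivialized along $D$. This defines a morphism
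\[
c:\cB\rightarrow X_d\times\Pic_{2\infty},
\]
where $\Pic_{2\infty}$ classifies line bundles trivialized on the divisor $2\infty$.

For $s\in Z$, condition (B2) shows that $\psi(\gamma)$ is the restriction of a rational function on $X$. This function is a unit outside $b\cup D$, and its orders along $b$ are bounded, because $\theta$ is finite. So the second component of $c(s)$ is the class of a divisor supported on $b$, with bounded multiplicities. Hence the closure $Z'$ of $c(Z)$ is generically finite over its image in $X_d$. In characteristic zero, it is generically unramified over $X_d$. Choose a closed point $s\in Z$ at which the summand has nonzero stalk, and such that $Z'\to X_d$ is unramified at $c(s)$.

The cotangent space of $\Pic_{2\infty}$ is $H^0(X,\Omega_X(2\infty))$. This linear system has no base point, so it contains a form $\omega_0$ with no zero on the finite set $X-U_s$. By unramifiedness, there is a function near $c(s)$ that vanishes on $Z'$ and has differential $\omega_0$ along $\Pic_{2\infty}$. Let $\Phi$ be its pull-back by $c$. It is defined near $s$ and vanishes on $Z$.

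We claim that $\cN_G^\xi\to\Hk_V\times\ab^1$, with second component $\Phi$, is smooth at each point $m=(E,\phi)$ above $s$. By Theorem \ref{smooth}, we need only show that $d\Phi$ is nonzero on the tangent space relative to $\Hk_V$. As in the proof of that theorem, each $\zeta$ in the kernel of \eqref{surj} gives such a tangent vector. On it, $d\Phi$ takes the value $\pm\Res_D\langle\psi\,\omega_0,\pr\zeta\rangle$.

Suppose that all these values vanish. The linear form then factors through \eqref{surj}, so it is given by some $\omega_1\in\kl^\perp$. By Lemma \ref{vanish}, $d\psi\cdot\omega_0$ is regular on $X-D$. By the choice of $\omega_0$, the section $d\psi$ is regular on all of $X$. The trace form of $\cF$ identifies $d\psi$ with $d\mu$, which is therefore a global section of $\kg_E$. Its eigenspaces split $\cF$. This gives $\deg_m(\mu)+\deg_m(-\mu)=0$, contrary to stability. The claim follows.

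The sheaf $\cS_V$ comes from $\Hk_V$, so it is locally acyclic for $\Phi$ near the fibre over $s$. By properness, its direct image is locally acyclic for $\Phi$ near $s$, and so is every direct summand. A locally acyclic complex supported in $\Phi^{-1}(0)$ is zero. This contradicts the choice of $s$.
\end{proof}

\section{Counting points}\label{s6}

Over $\cB^{ani}$, write $K_{G,V,\kappa}$ for the generalized $\kappa$-eigenspace of $\Lambda$ in $\bff_{G,*}\cS_V$. In this section $S_0=\Spec k_0$, with $k_0$ finite, and we identify $\ql$ with $\mathbb C$.

\begin{prop}\label{traces}
The complexes $K_{G,V,\kappa}$ and $\bigoplus_{H\in S_\kappa(G)}\cL_\eta\otimes K_{H,\eta^*V,1}$ have the same Frobenius trace at every $s\in\cB^{ani}(k_0)$.
\end{prop}

Fix $s$. Let $F=k_0(X)$, with ring of ad\`eles $\ab$. Let $\breve F=\bar k_0(X)$, with ring of ad\`eles $\breve\ab$ and Frobenius $\sigma$. The component $\tU_s^0$ has a rational point. So the torus $J$ is defined over $F$, and its arithmetic and geometric monodromy groups both equal $W_s$. At each $v\in D$, it is identified with the split torus $T$.

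If $W_s\not\subset\tW_G$, all the fibres in Proposition \ref{traces} are empty. So assume that $W_s\subset\tW_G$. Since $G$ is quasi-split, there is $\gamma_G\in G(F)$ with $\chi_G(\gamma_G)=a_G$ (\cite[sect. 2]{K1}, and \cite[8.6]{BS} for imperfect fields). Its centralizer is $J$. We fix Haar measures on the groups $J(F_v)$, independently of $G$, with $\vol J(\co_v)=1$ for $v\in U_s$. The groups $G(\co_v)$ have volume one.

\subsection{Orbital integrals}
We recall Kottwitz's homomorphism for tori (\cite[sect. 7]{K3}, \cite[ch. 11]{KP}). Let $x$ be a geometric point above $v$, with inertia and decomposition groups $I_v\subset\Gamma_v\subset W_s$. There is a functorial surjection $J(\breve F_x)\to(X_*)_{I_v}$, and $\sigma^{\deg v}-1$ is surjective on its kernel. Therefore
\[
J(\breve\ab)_\sigma=\bigoplus_v(X_*)_{\Gamma_v}.
\]
The torsion subgroup of $(X_*)_{\Gamma_v}$ is $H^1(F_v,J)$.

Let $v\notin D$, and let $\beta\in J(\breve F_x)$ represent a class in $(X_*)_{\Gamma_v}$. Consider the set of $g\in G(\breve F_x)$ with $\beta\sigma^{\deg v}(g)=g$. It is empty or a right $G(F_v)$-torsor. Let $\bO_v(\beta)$ be the integral of $f_{V,v}(g^{-1}\gamma_Gg)$ over its quotient by $J(F_v)$. This is the orbital integral of the stable conjugate of $\gamma_G$ with invariant $\beta$, or zero if there is none. If $W_s$ fixes $\kappa$, we put
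\[
\bO^\kappa_{\gamma_G}(f_{V,v})=\sum_\beta\kappa(\beta)\bO_v(\beta).
\]

The next lemma is essentially \cite[Prop. 7.5]{K2}. We include a proof for function fields.

\begin{lem}\label{ram}
If $W_s$ fixes $\kappa$ and $\bO^\kappa_{\gamma_G}(f_{V,v})\ne0$, then $I_v\subset W_H$.
\end{lem}
\begin{proof}
Write $\sigma$ for $\sigma^{\deg v}$. Let $G_1=(G\times T_G)/Z_G$, where $T_G$ is the torus of the pinning. The centre of $G_1$ is a torus, and $Q=G_1/G$ is a torus over $\co_v$. Let $J_1$ be the centralizer of $J$ in $G_1$.

Take an element of the kernel of $(X_*)_{I_v}\to X_*(J_1)_{I_v}$, and represent it by $j\in J(\breve F_x)$. Then $j=j_1^{-1}\sigma(j_1)$, with $j_1$ in the kernel of Kottwitz's homomorphism for $J_1$. The image of $j_1$ in $Q$ lies in $Q(\co_v)$. By Lang's theorem, it lifts to some $g_1\in G_1(\co_v)$. The map $g\mapsto j_1gg_1^{-1}$ identifies the domains of integration for $\beta j$ and $\beta$. It preserves the measure and the integrand, since conjugation by $g_1$ preserves each spherical double coset. Hence $\bO_v(\beta j)=\bO_v(\beta)$.

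So $\kappa$ is trivial on that kernel, and it extends to an $I_v$-invariant character $\kappa_1$ of $X_*(J_1)$. The derived group of $\hat G_1$ is simply connected. By Steinberg's theorem \cite{St}, the stabilizer of $\kappa_1$ in $W_G$ is generated by the reflections $s_\alpha$ with $\kappa(\alpha^\vee)=1$. This group is $W_H$.
\end{proof}

\subsection{Counting in an anisotropic fibre}
\begin{lem}\label{exact}
There is an exact sequence
\[
0\rightarrow\ker^1(F,J)\rightarrow J(\breve F)_\sigma\rightarrow\bigoplus_v(X_*)_{\Gamma_v}\rightarrow(X_*)_{W_s}\rightarrow0 .
\]
\end{lem}
\begin{proof}
The group $H^1(\breve F,\cdot)$ vanishes on tori. So the last three terms are right exact functors of the cocharacter lattice, and exactness at the last two can be checked on induced tori. There it says that the Frobenius coinvariants of the Picard group of a curve are $\ZZ$, which is Lang's theorem.

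Suppose that $j\in J(\breve F)$ is locally trivial and is fixed by $\sigma^l$. Then $j\sigma(j)\cdots\sigma^{l-1}(j)\in J(F)$ is bounded at every place, hence of finite order. So $j$ defines a class in $H^1(F,J)$. The kernel is therefore the finite group $\ker^1(F,J)$.
\end{proof}

\begin{prop}\label{count}
There is a constant $c_s$, independent of $G$, $V$ and $\kappa$, such that
\[
\Tr(\Fr_s,K_{G,V,\kappa})=c_s\prod_{v\notin D}\bO^\kappa_{\gamma_G}(f_{V,v})
\]
if $W_s$ fixes $\kappa$. Otherwise the trace is zero.
\end{prop}

Depending on conventions, $\kappa$ is to be replaced by $\kappa^{-1}$ on the right. This is harmless, as it changes neither $H$ nor $\eta$.

\begin{proof}
By Lang's theorem, the trivialization of $E_C$ multiplies all the counts below by $|C(k_0)|$, and we leave it aside. Since $H^1(\breve F,J)=0$, the groupoid of geometric points of the fibre is $[J(\breve F)\backslash\cX^0]$. Here $\cX^0$ is the degree zero part of a restricted product of subsets $\cX_x\subset G(\breve F_x)/G(\breve\co_x)$. For $x\notin D$, the set $\cX_x$ is defined by the bound on $g^{-1}\gamma_Gg$. For $v\in D$, the elements $\gamma_G$ and $\gamma$ are conjugate in $G(F_v)$, because $T$ is split. This identifies $\cX_x$ with $T(\breve F_x)/T(\breve\co_x)$ for $x$ above $v$. An element $\lambda\in\Lambda$ acts by $t^\lambda\in J(F_\infty)$.

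We first check that $\lambda$ has finite order on the reduced coarse moduli space. The conjugacy class of $\gamma_G$ is closed, so $\cX_x$ has bounded image in $J\backslash G$. Hence a compact open subgroup of $J(\ab)$ acts trivially on $\cX^0$. Let $J(\ab)^0$ be the kernel of the degree map to $X_*(C)$. By anisotropy, $J(F)\backslash J(\ab)^0$ is compact. So a power of $t^\lambda$ acts on $\cX^0$ as an element of $J(F)$, as required. Thus $\lambda\sigma$ is the Frobenius of a twisted form of the coarse space. The Grothendieck--Lefschetz formula computes its trace as a weighted count of fixed points.

The groupoid of fixed points is the disjoint union, over $j\in J(\breve F)_\sigma$, of the groupoids $[J(F)\backslash(\cX^0)^{\beta\sigma}]$ with $\beta=jt^\lambda$. By Lang's theorem, a fixed point has a representative $g\in G(\breve\ab)$ with $\beta\sigma(g)=g$. By (S2), its local term is $\prod_{v\notin D}f_{V,v}(g_v^{-1}\gamma_Gg_v)$ up to a sign.

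This sign is $+1$. Indeed, the valuations of $\gamma_G\in J(\breve F)$ add up to zero in $(X_*)_{W_s}$ by Lemma \ref{exact}. Those at the points of $D$ add up to zero by (B1). At any other point, the valuation and the relative position agree modulo coroots. Finally, $2\rho$ modulo $2$ is $\tW_G$-invariant and vanishes on coroots.

The degree map $J(F_\infty)\to X_*(C)$ is surjective. So the weighted cardinality of $[J(F)\backslash(\cX^0)^{\beta\sigma}]$ unfolds to
\[
\vol(J(F)\backslash J(\ab)^0)\prod_v\bO_v(\beta_v).
\]
Here, for $v\in D$, the factor $\bO_v(\beta_v)$ is $1$ if the class of $\beta_v$ is zero, and $0$ otherwise. The same description holds for almost all $v\notin D$. By Lemma \ref{exact}, the trace of $\lambda\sigma$ is
\[
|C(k_0)|\,|\ker^1(F,J)|\,\vol(J(F)\backslash J(\ab)^0)\sum_{\sum\beta_v=\lambda}\ \prod_v\bO_v(\beta_v),
\]
where the condition $\sum\beta_v=\lambda$ is read in $(X_*)_{W_s}$. By anisotropy, the image of $\Lambda$ in this group is its torsion subgroup. A character of $\Lambda$ given by $\kappa$ factors through this image exactly when $W_s$ fixes $\kappa$. Fourier inversion on this finite group, and linear independence of the characters of $\Lambda$, give the result.
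\end{proof}

\subsection{The endoscopic side}
Let $H\in S_\kappa(G)$ with $W_s\subset\tW_H$, and choose $\gamma_H\in H(F)$ as above. Let $\Delta_v$ be the value at $(\gamma_H,\gamma_G)$ of the Langlands--Shelstad factor $\Delta_0$ attached to $(H,\kappa,\eta)$ and to the pinning of $G$ \cite{LS}. We normalize class field theory and the Satake isomorphism by geometric Frobenius elements; see \cite{KS} for the corresponding sign conventions. We use the following known results.

\begin{thm}\label{FL}
\begin{enumerate}
\item For $v\ne\infty$, one has $\bO^1_{\gamma_H}(f_{\eta^*V,v})=\Delta_v\,\bO^\kappa_{\gamma_G}(f_{V,v})$.
\item Almost all $\Delta_v$ equal $1$, and $\prod_v\Delta_v=1$.
\item Suppose that $G$ and $H$ are split at $v$, and that $\gamma_G$ and $\gamma_H$ are conjugate to the same $\gamma\in T(F_v)$. Let $\omega_v$ be the character of $T(F_v)$ whose parameter is the restriction of $\eta$ to the local Galois group. Then
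\[
\Delta_v=\omega_v(\gamma)\prod_\alpha|1-\alpha(\gamma)|_v^{1/2},
\]
where $\alpha$ runs over the roots of $G$ that are not roots of $H$.
\end{enumerate}
\end{thm}

Part (1) is the fundamental lemma for the spherical Hecke algebra (\cite{CCH} or \cite{W} in large characteristic, \cite[Thm. 7.4]{BI} in general). Part (2) is the product formula (\cite[sect. 6.4]{LS}, and \cite[sect. 5]{Dil} for function fields). Part (3) follows from the definition. For a split torus one may take trivial $\chi$-data, and then only $\Delta_{III_2}$ and $\Delta_{IV}$ remain.

\begin{lem}\label{delta}
One has $\prod_{v\in D}\Delta_v=\Tr(\Fr_s,\cL_\eta)$.
\end{lem}
\begin{proof}
Apply Theorem \ref{FL}(3) at each $v\in D$. By (B1), the absolute values have product $1$. The map $t$ identifies the places of $D$ with places of $k_0(t)$. It identifies the $\omega_v$ with local components of the tame Hecke character $\omega$ attached to $\eta_\infty$.

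Write $\gamma=u\gamma'$, where $u=(u_i)_i$ and $\gamma'=(t^{-N}p_i(t))_i$. The element $\gamma'\in T(k_0(t))$ is a unit outside $D$ and takes the value $1$ at the pole of $t$. By reciprocity, $\prod_{v\in D}\omega_v(\gamma')=1$. The element $u$ is a unit on $D$, so it contributes only at $t=0$, where it gives $\omega_0(\tau(s))$. Reciprocity applied to $((t-\tau_i(s))/(t-1))_i$ shows that this is the trace of Frobenius on $\cL_\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{traces}]
There is at most one $H\in S_\kappa(G)$ with $W_s\subset\tW_H$, since necessarily $\tW_H=W_HW_s$. The fibres at $s$ for the other groups are empty. If there is such an $H$, apply Proposition \ref{count} to $G$ and to $H$. Theorem \ref{FL} and Lemma \ref{delta} give
\[
\Tr(\Fr_s,K_{H,\eta^*V,1})=\Big(\prod_{v\notin D}\Delta_v\Big)\Tr(\Fr_s,K_{G,V,\kappa})
=\Tr(\Fr_s,\cL_\eta)^{-1}\Tr(\Fr_s,K_{G,V,\kappa}).
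\]

It remains to show that such an $H$ exists whenever $\Tr(\Fr_s,K_{G,V,\kappa})\ne0$. In that case $W_s$ fixes $\kappa$, and Lemma \ref{ram} shows that every inertia group lies in $W_H$. By (B3), $W_s\cap W\subset W_H$. Hence $W_HW_s$ belongs to $S_\kappa(G)$.
\end{proof}

\section{Geometric stabilization}\label{s7}

\subsection{Over the enlarged base}
\begin{thm}\label{stabB}
Let $k$ be algebraically closed. For a suitable choice of $(Y,t)$, the complexes $K_{G,V,\kappa}$ extend from $\cB^{ani}$ to complexes on $\cB$ such that
\begin{align}
\bff^\xi_{G,*}\cS_V&\simeq\bigoplus_{\kappa\in\hat T/\hat C}K_{G,V,\kappa}\quad\text{for every generic }\xi,\label{dec}\\
K_{G,V,\kappa}&\simeq\bigoplus_{H\in S_\kappa(G)}\cL_\eta\otimes K_{H,\eta^*V,1}.\label{iso}
\end{align}
\end{thm}
\begin{proof}
\emph{Finite fields.} Suppose first that the data are defined over a finite field. By (S2) and Theorem \ref{smooth}, $\cS_V$ is pure of weight zero on $\cN_G$. By Theorem \ref{proper} and Deligne's theorem (see \cite{Sun} for stacks), both sides of \eqref{iso} are pure of weight zero on $\cB^{ani}$. By Proposition \ref{traces}, they have the same traces over every finite extension. So they have the same class in the Grothendieck group \cite[Thm. 1.1.2]{La1}.

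Their $i$-th perverse cohomology sheaves are pure of weight $i$, and therefore have isomorphic semisimplifications. By \cite[5.3.8, 5.4.5]{BBD}, the isomorphism \eqref{iso} holds on $\cB^{ani}$ over the algebraic closure.
\medskip

\emph{Characteristic zero.} Spread the data out over the spectrum $S_0$ of a finitely generated subring of $k$. Consider the finitely many complexes $\bff_{G,*}\cS_V$ and $\cL_\eta\otimes\bff_{H,*}\cS_{\eta^*V}$ on $\cB^{ani}$. After shrinking $S_0$, the complexes $R\mathcal Hom$ between them commute with base change, and their direct images on $S_0$ are lisse and commute with base change (\cite{De}, \cite[sect. 6.1]{BBD}). So the groups of morphisms between them are the same on the geometric generic fibre and on a geometric closed fibre, compatibly with composition and with $\Lambda$. Choosing a closed point of large characteristic, we obtain \eqref{iso} on $\cB^{ani}$ over $k$.

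Let $j:\cB^{ani}\to\cB$ be the inclusion. We extend $K_{G,V,\kappa}$ to $\cB$ as
\[
\bigoplus_ij_{!*}\,{}^pH^i(K_{G,V,\kappa})[-i].
\]
Then \eqref{iso} holds on $\cB$, because $\cL_\eta$ is lisse there. Theorem \ref{support} gives \eqref{dec}.
\medskip

\emph{Characteristic $p$.} Let $S_0$ be the spectrum of the ring of Witt vectors of $k$. The pointed curve $(X,\infty)$ lifts to $S_0$. So do the \'etale cover $X'$ and the tame covers through which the $V$ and the $\eta$ factor \cite[XIII]{SGA1}. We choose $(Y,t)$ over $S_0$ and construct $\cB$ and $\cN_G$ over $S_0$. The previous step applies to the geometric generic fibre, since it did not use \eqref{large}.

Define $K_{G,V,\kappa}$ on the special fibre as the nearby cycles of the complex with the same name on the geometric generic fibre. The sheaves $\cL_\eta$ are lisse over $S_0$, so \eqref{iso} is preserved. By (S1) and Theorems \ref{smooth} and \ref{proper}, the complex $\bff^\xi_{G,*}\cS_V$ is locally acyclic over $S_0$. Its nearby cycles are therefore its restriction to the special fibre, and \eqref{dec} is preserved. Over $\cB^{ani}$ this identification commutes with $\Lambda$. So $K_{G,V,\kappa}$ restricts there to the generalized $\kappa$-eigenspace.
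\end{proof}

\subsection{Proof of Theorems \ref{main1} and \ref{main2}}
Pull back Theorem \ref{stabB} along $\iota:\mathcal A^+\to\cB$. By \eqref{bc} and proper base change, $\iota^*\bff^\xi_{G,*}\cS_V$ is the pull-back of the complex $\nu_*f^\xi_*\cS_V$ on $\tA_{G_0}$. Pull-back along an affine space bundle is fully faithful on $D^b_c$, and idempotents split in this category. So the summands $\iota^*K_{G,V,\kappa}$ descend to complexes $K'_{G,V,\kappa}$ on $\tA_{G_0}$, and the isomorphisms \eqref{dec} and \eqref{iso} descend with them. Taking $G=G_0$ and restricting \eqref{iso} to the anisotropic locus proves Theorem \ref{main1}.

The category $D^b_c$ of a $k$-scheme of finite type has the Krull--Schmidt property. Thus a complex is determined by its class in the $\QQ$-vector space whose basis is the set of isomorphism classes of indecomposable objects. Fix once and for all a generic parameter for each group, and an embedding for each endoscopic datum, taking the identity when $H=G$. With these choices, the formula of Theorem \ref{main2} contains $K^{st}_{G,V}$ with positive multiplicity. Its other terms involve groups with fewer roots. By induction, the formula determines unique classes $[K^{st}_{G,V}]$ with rational coefficients. This proves uniqueness.

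Now fix $G_0$, a tuple for $G_0$, and any choice of embeddings for its endoscopic groups. Apply Theorem \ref{stabB} with these embeddings, the ones fixed above, and the finitely many tuples obtained by successive restriction. By \eqref{dec} and \eqref{iso}, the classes $[K'_{G,V,1}]$ satisfy the same recursion as the classes $\nu_*[K^{st}_{G,V}]$. By induction on the number of roots, they are equal.

For $G=G_0$, this shows that $[K^{st}_{G_0,V}]$ is the class of the complex $K'_{G_0,V,1}$, which extends $(f_*\cS_V)_{st}$. The descended isomorphisms \eqref{dec} and \eqref{iso} then give the formula of Theorem \ref{main2}, for the chosen embeddings and every generic $\xi$. \qed

\end{document}
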